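\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand\CC{\mathbb C}
\newcommand\ZZ{\mathbb Z}
\newcommand\DD{\mathbb D}
\newcommand\II{\mathbb I}
\newcommand\cE{\mathcal E}
\newcommand\cG{\mathcal G}
\newcommand\cH{\mathcal H}
\newcommand\cN{\mathcal N}
\newcommand\cO{\mathcal O}
\newcommand\cW{\mathcal W}
\newcommand\eS{\mathsf e}
\newcommand\La{\Lambda}
\newcommand\ka{\kappa}
\newcommand\vir{\mathrm{vir}}
\newcommand\vd{\mathrm{vd}}
\newcommand\pt{\mathrm{pt}}
\DeclareMathOperator\SW{SW}
\DeclareMathOperator\ch{ch}
\DeclareMathOperator\td{td}
\DeclareMathOperator\Td{Td}
\DeclareMathOperator\eu{eu}
\DeclareMathOperator\sh{sh}
\DeclareMathOperator\wt{wt}
\DeclareMathOperator\Res{Res}
\DeclareMathOperator\RHom{RHom}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

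\begin{document}
\title{The monopole cobordism and the Verlinde formula for surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Verlinde formula conjectured by G\"ottsche, Kool, and Williams for rank-two Higgs sheaves on a projective surface with a holomorphic two-form, on both the instanton and the monopole branch. This determines the $K$-theoretic Donaldson invariants of all surfaces with $b_1=0$ and $p_g>0$ in terms of Seiberg--Witten invariants. The proof uses the algebraic $\mathrm{SO}(3)$-monopole cobordism in a range where its instanton end contributes nothing.
\end{abstract}
\maketitle

\section{Introduction}
For a smooth, connected, complex projective surface $S$, we will use the canonical class $K$, the Euler class $\eS=c_2(S)$, and the number
\[
\chi:=\chi(\cO_S)=(K^2+\eS)/12 .
\]
We call $S$ \emph{standard} if $b_1(S)=0$ and $p_g(S)>0$. Its Seiberg--Witten invariants are written $\SW(\beta)$, for $\beta\in H^2(S;\ZZ)$.

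Let $M$ be the moduli space of rank-two sheaves on $S$ with Chern classes $c_1,c_2$ which are Gieseker semistable for a polarization $H$. When all of them are stable, $M$ has a virtual tangent bundle $T^\vir$ and a virtual class of dimension $\vd=4c_2-c_1^2-3\chi$. For a line bundle $L$ on $S$, let $\mu(L)\in H^2(M)$ be Donaldson's class, and set
\begin{equation}\label{eq:def}
\overline\chi_{-y}(M,L):=y^{-\vd/2}\int_{[M]^\vir}\ch(\La_{-y}T^{\vir\vee})\,\td(T^\vir)\,e^{\mu(L)} .
\end{equation}
By virtual Riemann--Roch \cite{FG}, this is the virtual $\chi_y$-genus twisted by the determinant line bundle with class $\mu(L)$. The value of the integral at $y=0$ is the \emph{$K$-theoretic Donaldson invariant} $\chi^\vir(M,\mu(L))$, the analogue for surfaces of a Verlinde number.

The answer involves $\bar\eta(q)=\prod_{n\ge1}(1-q^n)$, the theta functions $\theta_3(q,y)=\sum_{n\in\ZZ}q^{n^2}y^n$ and $\theta_2(q,y)=\sum_{n\in\ZZ+\frac12}q^{n^2}y^n$, and the following products over $n\geq1$:
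\begin{gather*}
U(q,y)=\prod_n\frac1{(1-q^n)^{10}(1-q^ny)(1-q^n/y)},\qquad
R(q,y)=\prod_n\Big(\frac{1-q^n/y}{1-q^ny}\Big)^{n},\\
V(q,y)=\prod_n\Big(\frac{(1-q^n)^2}{(1-q^ny)(1-q^n/y)}\Big)^{n^2},\qquad
X_*=\prod_n\Big(\frac{1+p^{4n}/y}{1+p^{4n}y}\Big)^{(-1)^nn},\\
X=\prod_{n\text{ odd}}\Big(\frac{(1-p^ny^{1/2})(1+p^ny^{-1/2})}{(1+p^ny^{1/2})(1-p^ny^{-1/2})}\Big)^{n}.
\end{gather*}
We prove the following conjecture of G\"ottsche, Kool, and Williams \cite{GKW}.

\begin{thm}\label{thm:inst}
Let $S$ be standard and assume that $M$ contains no strictly semistable sheaves. Then $\overline\chi_{-y}(M,L)$ is the coefficient of $p^\vd$ in
\begin{multline*}
2^{2-\chi+K^2}\,U(p^2,y)^\chi\Big(\frac{\bar\eta(p^4)^2}{\theta_3(p,y^{1/2})}\Big)^{K^2}V(p^2,y)^{L^2/2}R(p^2,y)^{LK}\\
\times\sum_\beta(-1)^{\beta c_1}\SW(\beta)\Big(\frac{\theta_3(p,y^{1/2})}{\theta_3(-p,y^{1/2})}\Big)^{\beta K}X^{L(K-2\beta)/2}.
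\end{multline*}
\end{thm}

The space $M$ lies in the moduli space $\cN$ of stable, trace-free Higgs sheaves with fixed determinant \cite{TT}. The group $\CC^*$ scales the Higgs field by a character $y$, and localization defines $\chi(\cN,\widehat\cO^\vir\otimes\mu(L))$ as in \cite{Th,GKW}. The fixed locus consists of $M$, which contributes $(-1)^\vd\,\overline\chi_{-y}(M,L)$, and the \emph{monopole branch}. Our second theorem is the other half of the conjecture in \cite{GKW}, with the products grouped differently. Write $b=y^{1/2}+y^{-1/2}$.

\begin{thm}\label{thm:mono}
Let $S$ be standard with $H_1(S;\ZZ)=0$, and assume that there are no strictly semistable Higgs sheaves with Chern classes $c_1,c_2$. Then the contribution of the monopole branch is the coefficient of $(-p)^\vd$ in
\begin{multline*}
\Big(\frac{U(p^8,y^2)}{p^3b}\Big)^\chi\Big(\frac{\bar\eta(p^4)^2}{\theta_2(p^4,y)}\Big)^{K^2}V(p^8,y^2)^{2L^2}R(p^8,y^2)^{2LK}\\
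\times\sum_{\beta\equiv K-c_1\ (2)}\SW(\beta)\Big(\frac{\theta_2(p^4,y)}{\theta_3(p^4,y)}\Big)^{\beta K}y^{L(\beta-K)/2}X_*^{L(K-2\beta)}.
\end{multline*}
\end{thm}

\subsection{Background and applications}
G\"ottsche, Nakajima, and Yoshioka studied $K$-theoretic Donaldson invariants in \cite{GNY1}, where they computed the wall-crossing terms for $p_g=0$. For $p_g>0$, a limit of Theorem \ref{thm:inst} gives the Verlinde formula proposed in \cite{GKW}.

\begin{cor}\label{cor:Verlinde}
Under the hypotheses of Theorem \ref{thm:inst}, $\chi^\vir(M,\mu(L))$ is the coefficient of $p^\vd$ in
\[
\frac{2^{2-\chi+K^2}}{(1-p^2)^{\chi+(L-K)^2/2}}\sum_\beta(-1)^{\beta c_1}\SW(\beta)\Big(\frac{1+p}{1-p}\Big)^{(K/2-\beta)(L-K)} .
\]
If $S$ is minimal of general type, this is the coefficient of $p^\vd$ in
\[
2^{3-\chi+K^2}(1+p)^{K(L-K)}(1-p^2)^{-\chi(L)} .
\]
\end{cor}

A different limit, Corollary \ref{cor:GN}, gives the interpolation between the formulas of Witten and of Vafa and Witten proposed by G\"ottsche and Nakajima in the appendix to \cite{GK1}.

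The evidence in \cite{GKW} consists of K3 surfaces \cite{Go} and of computer calculations to finite order. Kim, Manschot, Moore, Tao, and Zhang \cite{KMMTZ} derived Corollary \ref{cor:Verlinde} from a path integral. For $L=0$, Theorem \ref{thm:inst} is the formula conjectured in \cite{GK1}, and Theorem \ref{thm:mono} is due to Arbesfeld, Kool, and Laarakker \cite{AKL}, whose result we use. Our subject is the dependence on $L$. Mochizuki's formula \cite{Mo}, recently reproved and extended by Kool, Manschot, and Thomas \cite{KMT}, expresses \eqref{eq:def} through residues of integrals over Hilbert schemes, but does not evaluate them. Joyce has announced in lectures a general structure theorem for such invariants, which we do not use.

Our method comes from the proof by Feehan and Leness \cite{FL} of the superconformal simple type condition. They choose a pairing for which the instanton end of the $\mathrm{SO}(3)$-monopole cobordism vanishes for dimensional reasons, so that the cobordism becomes a relation among the reducibles. They solve that relation by induction from a non-zero leading coefficient, and they find universal coefficients on test manifolds and their blow-ups. We apply these steps to Mochizuki's algebraic version of the cobordism, so the gluing hypothesis of \cite{FL} is not needed. Here the vanishing removes an error term from a recursion, which then reduces \eqref{eq:def} to ordinary Donaldson invariants.

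The recursion uses the nested Hilbert schemes of \cite{EGL,Le}. It is a form of Nekrasov's $qq$-character equation \cite{Nek}, and of the Hecke operator formulas in \cite{Ne,MMSV}. We also borrow from physics the shift of the mass parameter by $K/2$; compare \cite{OP,MM}. We show that $L$ and $K$ enter the answer through shifts of the two arguments of the same functions. Consequently, the coefficient of $\beta K$ determines that of $\beta L$, and the coefficient of $L^2$ determines that of $LK$.

\subsection{Outline}
Section \ref{sec:prelim} states the results that we quote. In Section \ref{sec:cobordism}, we derive the recursion and show that the vanishing holds for every $c_1$. We compute the leading term of the recursion in Section \ref{sec:leading}, and deduce a formula for all descendent integrals on $M$. Section \ref{sec:coeff} reduces each branch to four universal series. We determine these on a K3 surface and its blow-up in Section \ref{sec:main}.

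\section{Preliminaries}\label{sec:prelim}
All surfaces have $b_1=0$. Thus $A:=H^*(S;\CC)$ is commutative, and we grade it by complex degree. A function is evaluated on an element of $A$ by Taylor expansion about the degree-zero part of that element.

\subsection{Seiberg--Witten invariants}
We follow the convention of \cite{Mo}, in which $\beta$ labels the spin$^c$ structure with class $2\beta-K$. On a standard surface, there are finitely many \emph{basic classes}, meaning those with $\SW(\beta)\ne0$. They are algebraic and obey $\beta^2=\beta K$ and $0\le\beta H\le KH$. Hence $\ka=K-2\beta$ obeys $\ka^2=K^2$.

On a K3 surface, the only basic class is $0$, and $\SW(0)=1$. On a minimal surface of general type, the basic classes are $0$ and $K$, with invariants $1$ and $(-1)^\chi$. On a blow-up $\widehat S$ with exceptional curve $C$, they are $\beta$ and $\beta+C$, each with invariant $\SW(\beta)$.

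\subsection{Descendents}
For $r\in\{1,2\}$, let $\DD_r$ be the polynomial algebra on symbols $\ch_k(\gamma)$, where $k\ge2$, which are linear in $\gamma\in A$. Define $\ch_k\in\DD_r\otimes A$ by $\int_S\gamma\ch_k=\ch_k(\gamma)$, and put $\ch_0=r$ and $\ch_1=0$. On a family $E$ of rank-$r$ sheaves, $\ch_k$ is evaluated as $\ch_k(E\otimes(\det E)^{-1/r})$. Then $\mu(\gamma)=-\ch_2(\gamma)$. Let $\DD_\mu\subset\DD_2$ be the subalgebra generated by the $\ch_2(\gamma)$. On $M$, the class $\ch_2(1)$ is the scalar $-(4c_2-c_1^2)/4$.

With $\partial=d/dx$, define
\[
\Td=1-\tfrac12K\partial+\tfrac1{12}(K^2+\eS)\partial^2=e^{-K\partial/2}\widehat A,\qquad
\widehat A=1-\tfrac1{24}(K^2-2\eS)\partial^2 .
\]
Let $E$ and $F$ be two families, let $\RHom$ be taken along $S$, and let $G''=g$. By Grothendieck--Riemann--Roch, the sum of $g$ over the Chern roots of $-\RHom(E,F)$ is
\begin{equation}\label{eq:GRR}
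-\int_S\sum_{k\ge0}(\Td G)^{(k)}(0)\,\ch_k(E^\vee\otimes F).
\end{equation}
Adding a linear function to $G$ does not change this integral. Put $y=e^{-z}$ and $\sh(x)=e^{x/2}-e^{-x/2}$. Let $\Phi$ be the multiplicative class defined by $x\sh(x+z)/\sh(x)$. Then
\[
\overline\chi_{-y}(M,L)=\int_{[M]^\vir}\Phi(T^\vir)e^{\mu(L)},\qquad T^\vir=-\RHom(E,E)_0 ,
\]
and \eqref{eq:GRR} writes the integrand as a series in $\DD_2$.

Let $I_1,I_2$ be the universal ideal sheaves for $S^{[n_1]}\times S^{[n_2]}$, and let $a\in A$ have degree-zero part $a_0\neq0$. We write $\cE_a=\cE_1\oplus\cE_2$ for the formal family with $\ch\cE_1=e^{-a}\ch I_1$ and $\ch\cE_2=e^a\ch I_2$, where $a$ is counted as having degree one. Set
\[
N=-\RHom(\cE_1,\cE_2)-\RHom(\cE_2,\cE_1),\qquad \nu_a=\eu(N^\circ)/\eu(N),
\]
where ${}^\circ$ denotes the value for $n_1=n_2=0$. If $a=s+\xi/2$, with $\xi$ a divisor class and $s$ the first Chern class of a character $\mathfrak s$ of $\CC^*$, these are equivariant Euler classes. For general $a$, multiplicative classes of $N-N^\circ$ are defined by \eqref{eq:GRR}, with derivatives taken at $\pm2a$ in place of $0$.

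\subsection{Donaldson invariants}
For $\ka\in H^2(S)$ with $\ka^2=K^2$, define a linear functional on $\DD_\mu$ by
\begin{equation}\label{eq:W0}
\big\langle e^{\ch_2(t)}\big\rangle_\ka=\exp\int_SW(pe^{-t/4}),\qquad W(p)=4p^2+4\ka p+\tfrac14(K^2+\eS)\log p,
\end{equation}
for $t\in A$. Writing $[p^n]$ for the coefficient of $p^n$, set
\begin{equation}\label{eq:Witten}
\cW^{c_2}(Q)=2^{2-\chi+K^2}\sum_\beta(-1)^{\beta c_1}\SW(\beta)\,[p^{4c_2-c_1^2}]\langle Q\rangle_{K-2\beta}.
\end{equation}

\begin{thm}[{\cite{GNY2}}]\label{thm:GNY}
If $S$ is standard and $c_1H$ is odd, then $\int_{[M]^\vir}Q=\cW^{c_2}(Q)$ for all $Q\in\DD_\mu$.
\end{thm}

This is Witten's formula in the complex orientation. Indeed, for $\alpha\in H^2(S)$ and $t=-\alpha-\lambda\,\pt$, the right-hand side of \eqref{eq:W0} is $p^{3\chi}\exp((\alpha^2/2+2\lambda)p^2+\ka\alpha\,p)$.

\subsection{The cobordism formula}
Let $\chi_E=2\chi+c_1(c_1-K)/2-c_2$. For $P\in\DD_2$, define a Laurent polynomial in $s$ by
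\[
\II^{c_2}(P)=-2^{1-\chi_E}\sum_{\beta,n_1,n_2}\SW(\beta)\int_{S^{[n_1]}\times S^{[n_2]}}
\frac{P(\cE_a)\,\eu(\cO(\beta)^{[n_1]})\,\eu(\cO(c_1-\beta)^{[n_2]}\mathfrak s^2)}{\eu(N)\,(2s)^{n_1+n_2-\chi}},
\]
where $a=s+c_1/2-\beta$ and $n_1+n_2=c_2-\beta(c_1-\beta)$. Let $\II_j^{c_2}(P)$ be the coefficient of $s^j$.

\begin{thm}[Mochizuki]\label{thm:Mo}
Let $S$ be standard. Assume that $M$ contains no strictly semistable sheaves, that $c_1H>2KH$, and that $0\le j<\chi_E$. Then $\II^{c_2}_0(P)=\int_{[M]^\vir}P$, and $\II_j^{c_2}(P)=0$ if $j>0$.
\end{thm}

The case $j=0$ is \cite[Theorem 1.4.6]{Mo}, normalized as in \cite[Section 2]{GK1}. The case $j>0$ comes from the same transition formula, as follows. Mochizuki proves that formula for $P\omega^k$ with any $k\ge0$, where $\omega$ is the hyperplane class on the spaces of Bradlow pairs; see Section 1.2.1 of the arXiv version of \cite{Mo}. The class $\omega^k$ enters each reducible term only as a factor $s^k$, and the case $j=0$ is $k=\chi_E-1$. Taking $k=\chi_E-1-j$ identifies $\II^{c_2}_j(P)$ with the integral of $P\omega^k$ over the space of pairs adjacent to $M$. That space is the virtual projective bundle of $R\Gamma(E)$ over $M$, so $\omega^k$ pushes forward to a Segre class of degree $-j$, which is zero. This is the algebraic counterpart of the vanishing used in \cite{FL}.

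\subsection{The monopole branch}
With $T=-\RHom(\cE_a,\cE_a)_0$, define
\[
Z(a,L)=\sum_{n_1,n_2}p^{4(n_1+n_2)}\int_{S^{[n_1]}\times S^{[n_2]}}\Phi(T-T^\circ)\,\nu_a\exp\Big(-\!\int_SL\,(\ch_2I_1+\ch_2I_2)\Big).
\]
Let $2a=w+\xi$, with $w\in\CC$ and $\xi$ a divisor class. The coefficients of $Z(a,L)$ are regular at $w=z$, for generic $z$. A pole there could only come from the factor $\sh(x+z)$ applied to $R\Gamma(\cO(-\xi))-\RHom(I_2,I_1(-\xi))$. That class has rank $n_1+n_2$ and no Chern classes above its rank \cite{CO,GT}, so its equivariant Euler class is a polynomial in $z-w$. We may therefore define $Z_\beta(L)$ as the value of $Z(a,L)$ at $2a=z+\beta-K$.

\begin{thm}[{\cite{GT,La,GKW}}]\label{thm:GT}
Under the hypotheses of Theorem \ref{thm:mono}, the contribution of the monopole branch is the coefficient of $(-p)^\vd$ in
\[
\sum_{\beta\equiv K-c_1\ (2)}\SW(\beta)\,(p^3b)^{-\chi}(pb)^{\beta K-K^2}y^{L(\beta-K)/2}Z_\beta(L).
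\]
\end{thm}

To compare with those references, note that up to a twist the fixed sheaves are $I_1\oplus I_2(\beta-K)y^{-1}$, and that the virtual tangent bundle of $\cN$ is $T-T^\vee y$. The virtual class of the fixed locus pushes forward to $\SW(\beta)c_{n_1+n_2}(R\Gamma(\cO(\beta))-\RHom(I_1,I_2(\beta)))$. The factor in front of $Z_\beta(L)$ is the term with $n_1=n_2=0$.

\subsection{Known values}
We will use the following three computations.

\begin{thm}[{\cite{Go}; see also \cite{GKW}}]\label{thm:K3}
On a K3 surface,
\[
\sum_n\overline\chi_{-y}(S^{[n]},L)\,q^n=U(q,y)^2V(q,y)^{L^2/2}.
\]
If $c_1H$ is odd, then $\overline\chi_{-y}(M,L)=\overline\chi_{-y}(S^{[\vd/2]},L)$.
\end{thm}

\begin{thm}[{\cite{KLT}}]\label{thm:KLT}
Let $c_1H$ be odd and $k\in\{0,1\}$. Let $\widehat M$ be the moduli space on $\widehat S$ with first Chern class $c_1-kC$, for a polarization close to $H$. Then
\[
\sum_{c_2}\overline\chi_{-y}(\widehat M,0)\,p^{\vd(\widehat M)}=\Theta_k\sum_{c_2}\overline\chi_{-y}(M,0)\,p^{\vd(M)},\qquad
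\Theta_k=\frac{\sum_{n\in\ZZ+k/2}p^{4n^2}y^n}{\bar\eta(p^4)^2}.
\]
\end{thm}

\begin{thm}[{\cite{AKL}}]\label{thm:AKL}
If $\beta$ is a basic class, then
\[
(pb)^{\beta K-K^2}Z_\beta(0)=U(p^8,y^2)^\chi\Big(\frac{\bar\eta(p^4)^2}{\theta_2(p^4,y)}\Big)^{K^2}\Big(\frac{\theta_2(p^4,y)}{\theta_3(p^4,y)}\Big)^{\beta K}.
\]
\end{thm}

\section{The cobordism with vanishing instanton end}\label{sec:cobordism}
In this section, we show that the reducible terms of the cobordism satisfy a recursion in $c_2$, with an error term divisible by $s^{-1}$. We then prove the vanishing result that will remove the error.

\subsection{The recursion}
Define a series and a ring homomorphism $\sigma_x:\DD_r\to\DD_r\otimes A[x]$ by
\[
Y(x)=x^r\exp\Big(-\sum_{k\ge2}(k-1)!\,\ch_k\,x^{-k}\Big),\qquad
\sigma_x\ch_k(\gamma)=\ch_k(\gamma)-\gamma\,[e^x\td(S)^{-1}]_{k-2}.
\]
Here $[\ \cdot\ ]_i$ is the part of degree $i$, with $\deg x=1$. For a family with Chern roots $x_i$, the series $Y(x)$ is $\prod(x-x_i)$. For $D\in\DD_r$, polynomials $g,h$ in $x$ with coefficients in $A$, and a variable $\La$, set
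\begin{equation}\label{eq:Hecke}
\cH_h(D,g)=\int_S\Res\,g(x)\Big(Y(x+K)\,D+(-1)^r\La\,h(x)\frac{\sigma_xD}{Y(x)}\Big),
\end{equation}
where $\Res$ takes the coefficient of $x^{-1}$. Functionals on $\DD_r$ will always be extended linearly over $\La$.

\begin{lem}\label{lem:rank1}
The functional $D\mapsto\sum_n\La^n\int_{S^{[n]}}D$ on $\DD_1$ vanishes on every $\cH_1(D,g)$.
\end{lem}

\begin{proof}
Let $S^{[n,n+1]}$ parametrize pairs of ideals $I'\subset I$ whose quotient has length one. Let $\ell$ be the first Chern class of the line bundle $I/I'$, and let $\rho$ and $\rho'$ be the maps to $S^{[n]}\times S$ and $S^{[n+1]}\times S$. These are the projectivizations of $I$ and of $\mathcal Ext^1(I',K)$, and each is cut out of a projective bundle by a regular section. The Segre class formula gives (see \cite{EGL,Le,Ne})
\[
\rho_*\ell^j=\Res x^j/Y_I(x),\qquad \rho'_*\ell^j=\Res x^jY_{I'}(x+K).
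\]
The diagonal $\Delta$ obeys $\ch\cO_\Delta=\Delta_*\td(S)^{-1}$, so $D(I')=(\sigma_\ell D)(I)$. We integrate $g(\ell)D(I')$ over $S^{[n,n+1]}$ using each of the two maps and obtain
\begin{equation}\label{eq:nested}
\int_{S^{[n+1]}\times S}\Res g(x)Y(x+K)D=\int_{S^{[n]}\times S}\Res g(x)\frac{\sigma_xD}{Y(x)}.
\end{equation}
On $S^{[0]}$ we have $Y(x)=x$, so the term of order $\La^0$ also vanishes.
\end{proof}

\begin{lem}\label{lem:rank2}
\begin{enumerate}
\item If $a_0\ne0$, the functional
\[
D\mapsto\sum_{n_1,n_2}\La^{n_1+n_2}\int_{S^{[n_1]}\times S^{[n_2]}}D(\cE_a)\,\nu_a
\]
on $\DD_2$ vanishes on every $\cH_1(D,g)$.
\item The functional $D\mapsto\sum_{c_2}\La^{c_2}\II^{c_2}(D)$ vanishes on every $\cH_h(D,g)$, where $h=1+(x+c_1/2)/s$.
\end{enumerate}
\end{lem}

\begin{proof}
On $\cE_a$ we have $Y=Y_1Y_2$, where $Y_1(x)=Y_{I_1}(x+a)$ and $Y_2(x)=Y_{I_2}(x-a)$. By nilpotence, $Y$ and $1/Y$ are rational in $x$ with poles only at $\pm a_0$. Hence $\Res$ is the sum of the residues at these two points.

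Replace $I_1$ by $I_1'$ as in the previous proof, and put $x=\ell-a$. Then $D$ becomes $\sigma_xD$. By \eqref{eq:GRR}, the class $N$ acquires the Chern roots $x-x_i$ and $x_i-x-K$, where the $x_i$ are the roots of $\cE_2$. Thus $\eu(N)$ is multiplied by $-Y_2(x)Y_2(x+K)$.

Apply \eqref{eq:nested} on the first factor to the class $D\nu_a$ and the function $g(x)Y_2(x+K)$, which is regular at $-a_0$. The result is
\[
\int_{S^{[n_1+1]}\times S^{[n_2]}\times S}\Res_{-a_0}gY(x+K)D\,\nu_a=-\int_{S^{[n_1]}\times S^{[n_2]}\times S}\Res_{-a_0}g\,\frac{\sigma_xD}{Y(x)}\,\nu_a .
\]
The second factor gives the same identity for the residues at $a_0$. Adding the two proves (1).

For (2), fix $\beta$. Up to a factor independent of $n_1$ and $n_2$, the integrand of $\II$ is $D\nu_a$ times
\[
s^{-n_1-n_2}\eu(\cO(\beta)^{[n_1]})\,\eu(\cO(c_1-\beta)^{[n_2]}\mathfrak s^2).
\]
Adding a point to the first factor multiplies this class by $(\ell+\beta)/s$, where $x=\ell-a$. Adding a point to the second multiplies it by $(\ell+c_1-\beta+2s)/s$, where $x=\ell+a$. Both multipliers equal $h(x)$, so the proof of (1) applies.
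\end{proof}

\subsection{The vanishing result}
The recursion passes through smaller values of $c_2$, where strictly semistable sheaves may occur. We deal with these by blowing up.

\begin{prop}\label{prop:vanish}
Let $S$ be standard, $c_1H>2KH$, and $Q\in\DD_\mu$. Whether or not there are strictly semistable sheaves, we have
\[
\II_0^{c_2}(Q)=\cW^{c_2}(Q)\quad\text{if }\chi_E>0,\qquad \II^{c_2}_j(Q)=0\quad\text{if }0<j<\chi_E .
\]
\end{prop}

\begin{proof}
When $c_1H$ is odd, this follows from Theorems \ref{thm:GNY} and \ref{thm:Mo}. In general, we may assume that $Q$ is a polynomial in $\mu(\pt)$ and the $\mu(\alpha)$ with $\alpha\in H^2(S)$, because $\ch_2(1)$ is a scalar.

On $\widehat S$, take the class $c_1+C$ and the polarization $dH-C$, with $d$ large and even. Their product is odd, the slope inequality persists, and $\chi_E$ is unchanged. The proposition therefore holds on $\widehat S$. Directly from \eqref{eq:Witten},
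\begin{equation}\label{eq:Wblow}
\widehat\cW^{c_2}(\mu(C)Q)=-\cW^{c_2}(Q).
\end{equation}
It remains to prove the same identity for $\II$.

For $Q=e^{\mu(\alpha)+\lambda\mu(\pt)}$, each summand of $\sum\La^{c_2}\II^{c_2}(Q)$ is $\SW(\beta)$ times a product of universal series. The exponents are $\lambda$, $\chi$, and the intersection numbers of $K,\beta,c_1,\alpha$; see \cite{EGL,GNY2} and \cite[Section 2.2]{GK2}. Pass to $\widehat S$, replace $\alpha$ by $\alpha+\tau C$, and replace $\beta$ by $\beta$ or $\beta+C$. The exponents change by amounts independent of $S,\beta,c_1,\alpha$. Differentiating at $\tau=0$ gives a universal series $B$ with
\begin{equation}\label{eq:B}
\sum_{c_2}\La^{c_2}\,\widehat\II^{c_2}(\mu(C)Q)=B\sum_{c_2}\La^{c_2}\,\II^{c_2}(Q).
\end{equation}
For homogeneous $Q$, the expression $\II^{c_2}(Q)$ is a multiple of $s^{\deg Q-\vd}$. Hence $B$ is a power series in $\La/s^4$.

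Suppose that $B=-1+c(\La/s^4)^n+\cdots$ for some $n\ge0$. Let $S$ be an elliptic K3 surface with section $\Sigma$ and fiber $f$, and take
\[
c_1=\Sigma+(n-2)f,\qquad c_2=n,\qquad Q=\mu(\pt)^n .
\]
Then $\chi_E=1$ and $\vd=2n$. For a suitable polarization $H=\Sigma+d'f$, the number $c_1H$ is odd and positive. The proposition holds on both $S$ and $\widehat S$, so \eqref{eq:Wblow} and \eqref{eq:B} give $c\,\II^0_{4n}(Q)=0$. For $c_2=0$, the only term has $n_1=n_2=0$. There $\mu(\pt)=-s^2$ and $\vd=-2n$, so $\II^0(Q)$ is a non-zero multiple of $s^{4n}$. Thus $c=0$. We conclude that $B=-1$, which completes the proof.
\end{proof}

\section{The leading term computation}\label{sec:leading}
We now show that the relations \eqref{eq:Hecke} are triangular. Give $\ch_k(\gamma)$ the \emph{weight} $k-r$, so that $\DD_\mu$ is the part of $\DD_2$ of weight zero.

\begin{lem}\label{lem:leading}
Let $D$ be a monomial and $j\ge0$. Assume that $h=1$, or that $r=2$ and $h$ is linear in $x$. Then
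\[
\cH_h(D,\gamma x^j)=-(j+r)!\,\ch_{j+r+1}(\gamma)\,D+(\text{terms of weight less than }\wt D+j+1).
\]
\end{lem}

\begin{proof}
The series $\Res x^jY(x+K)$ is homogeneous of degree $j+r+1$ in $K$ and the $\ch_k$. Apart from $-(j+r)!\ch_{j+r+1}$, each of its monomials contains $K$ or at least two factors $\ch_k$. After K\"unneth decomposition, such a monomial has weight less than $j+1$.

In the second term of \eqref{eq:Hecke}, the map $\sigma_x$ trades a factor of weight $k-r$ for at most $k-2$ powers of $x$. Moreover, $\Res x^i/Y(x)$ has weight at most $\max(0,i-r)$. Hence that term has weight at most $\wt D+j$.
\end{proof}

\begin{lem}\label{lem:normal}
Let $\mathcal R\subset\DD_2[\La]$ be the $\CC[\La]$-span of the elements $\cH_1(D,g)$. Then $\DD_2[\La]=\DD_\mu[\La]\oplus\mathcal R$.
\end{lem}

\begin{proof}
Lemma \ref{lem:leading} and induction on weight show that the two subspaces span. Suppose that $\La^iQ+O(\La^{i+1})$ lies in both, with $Q\in\DD_\mu$. Apply the functional in Lemma \ref{lem:rank2}(1) and take the coefficient of $\La^i$. This shows that $Q$ vanishes at $\ch_2=a^2$ whenever $a_0\ne0$. These squares are dense in $A$, so $Q=0$.
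\end{proof}

Set $\La=p^4$. By Lemma \ref{lem:normal}, each functional $\langle\,\cdot\,\rangle_\ka$ has a unique extension to $\DD_2$ which vanishes on $\mathcal R$. We keep the same notation for the extension, so that \eqref{eq:Witten} defines $\cW^{c_2}$ on all of $\DD_2$.

\begin{thm}\label{thm:desc}
Let $S$ be standard and assume that $M$ contains no strictly semistable sheaves. Then $\int_{[M]^\vir}P=\cW^{c_2}(P)$ for every $P\in\DD_2$.
\end{thm}

\begin{proof}
Twisting the sheaves by a multiple of $H$ changes neither side. We may therefore assume that $c_1H>2KH$ and $\chi_E>\wt P$. Let $h=1+(x+c_1/2)/s$. Each application of Lemma \ref{lem:leading} lowers the weight and introduces at most one factor $s^{-1}$. Modulo the span of the $\cH_h(D,g)$, we obtain a finite sum
\[
P\equiv\sum_{k\ge0}\ \sum_{0\le j\le\wt P}\La^ks^{-j}P_{k,j},\qquad P_{k,j}\in\DD_\mu .
\]
Putting $s^{-1}=0$ shows that $P\equiv\sum_k\La^kP_{k,0}$ modulo $\mathcal R$. Lowering $c_2$ increases $\chi_E$, so Proposition \ref{prop:vanish} applies to every term below. Hence
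\begin{align*}
\int_{[M]^\vir}P=\II_0^{c_2}(P)
&=\sum_{k,j}\II_j^{c_2-k}(P_{k,j})&&\text{(by Theorem \ref{thm:Mo} and Lemma \ref{lem:rank2})}\\
&=\sum_k\cW^{c_2-k}(P_{k,0})&&\text{(by Proposition \ref{prop:vanish})}.
\end{align*}
The last sum is $\cW^{c_2}(P)$.
\end{proof}

\section{Universal coefficients}\label{sec:coeff}

\subsection{Cumulants}
Let $\langle\,\cdot\,\rangle$ be either $\langle\,\cdot\,\rangle_\ka$ or the rank-one functional of Lemma \ref{lem:rank1}. Fix $t\in A$, and write $\tilde p=pe^{-t/4}$ and $\tilde\La=\La e^{-t}$. The \emph{cumulant} of $D_1,\dots,D_n\in\DD_r$ is the coefficient of $\tau_1\cdots\tau_n$ in
\[
\log\Big\langle\exp\Big(\ch_2(t)+\sum_i\tau_iD_i\Big)\Big\rangle .
\]
We assign degree $1$ to $\tilde p,K,\ka$, degree $2$ to $\eS$, and degree $2r$ to $\tilde\La$.

\begin{prop}\label{prop:local}
Let $f_1,\dots,f_n$ be monomials in the $\ch_k$, of degrees $d_1,\dots,d_n$. There is a polynomial $w$, independent of $S$, $\ka$, and $t$, such that for all $\gamma_i\in A$ the cumulant of the elements $\int_S\gamma_if_i$ equals $\int_S\gamma_1\cdots\gamma_n\,w$. It is homogeneous of degree $2+\sum(d_i-2)$.

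For $r=2$, it is a polynomial in $\tilde p,K,\ka,\eS$, invariant under $(\tilde p,\ka)\mapsto(-\tilde p,-\ka)$. For $r=1$, it is a polynomial in $\tilde\La,K,\eS$. The latter statement also holds for the product of two rank-one functionals.
\end{prop}

\begin{proof}
We first reduce to linear monomials. Let $\{\eta_i\}$ and $\{\eta^i\}$ be dual bases of $A$, and expand each $\int_S\gamma_if_i$ by substituting $\ch_k=\sum_j\ch_k(\eta_j)\eta^j$. A cumulant of products is a sum of products of cumulants of the factors. The sum runs over the partitions of the factors into blocks which connect all of the products.

Each such partition defines a connected graph, with a vertex for each $f_i$, a vertex for each block, and an edge for each factor. Assume the proposition for the blocks. The identity $\sum_j\eta_j\int_S\eta^j\gamma=\gamma$ contracts the edges of a spanning tree, leaving a single integral over $S$. Each remaining edge contributes $\sum_j\eta_j\eta^j=\eS$. The result has the required form, degree, and symmetry. Only blocks whose weight is at most the total weight of the $f_i$ have been used.

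We now treat linear monomials by induction on total weight. Weight zero occurs only for $r=2$, where the cumulants are derivatives of \eqref{eq:W0} and the assertion is clear. For the inductive step, take
\[
D=\exp\Big(\ch_2(t)+\sum_i\tau_i\ch_{k_i}(\gamma_i)\Big),
\]
so that
\[
\La\,\sigma_xD=\tilde\La\,D\exp\Big(-\sum_i\tau_i\gamma_i[e^x\td(S)^{-1}]_{k_i-2}\Big).
\]
Divide the identity $\langle\cH_1(D,\gamma x^j)\rangle=0$ by $\langle D\rangle$, and take the coefficient of $\tau_1\cdots\tau_n$. This expresses the cumulant of $\ch_{j+r+1}(\gamma),\ch_{k_1}(\gamma_1),\dots,\ch_{k_n}(\gamma_n)$ as a sum of other cumulants. In each of them, any $\gamma_i$ which no longer labels an entry multiplies $\gamma$. All have smaller total weight, by the estimates in Lemma \ref{lem:leading}, so the first part of the proof applies to them. The identity is homogeneous, and for $r=2$ it involves $\tilde p$ only through $\tilde\La=\tilde p^4$. This completes the induction.

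For a product of two functionals, the mixed linear cumulants vanish and the same reduction applies.
\end{proof}

In rank one, the relation with $j=0$ says that the cumulant of $\ch_2(\gamma)$ is $-\int_S\gamma\tilde\La$. Therefore
\begin{equation}\label{eq:rank1base}
\langle e^{\ch_2(t)}\rangle=\exp\int_S\La e^{-t}\qquad(r=1).
\end{equation}
In rank two, homogeneity shows that $\langle P\rangle_\ka$ is a multiple of $p^{3\chi+d}$ when $P$ has cohomological degree $d$. Hence Theorem \ref{thm:desc} applies degree by degree to series in $\DD_2$.

\subsection{The mass shift}
Define
\[
m:=z-K/2\in A .
\]
We apply \eqref{eq:GRR} to $g(x)=\log\sh(x+z)+\log(x/\sh x)$. Choose $G_1$ with $G_1''=\log\sh$, and let $G_0$ be the even function with $G_0''=\log(x/\sh x)$ which vanishes to fourth order at $0$. Then
\[
\Td\,G=(\widehat AG_1)(x+m)+\Td\,G_0(x).
\]
For a normalized family of rank $r$, the class $\ch_k(E^\vee\otimes E)$ is zero for odd $k$, is $r^2$ for $k=0$, and is $2r\ch_2$ for $k=2$. The term with $k=0$ and the removal of the trace together contribute $(1-r^2)\chi\log\sh z$. Thus
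\begin{equation}\label{eq:Phi}
\Phi(T^\vir)=\sh(z)^{(1-r^2)\chi}\exp\int_S\big(-2r\log\sh(m)\,\ch_2+\cG\big).
\end{equation}
Here $\cG$ is a universal sum of monomials in $K,\eS,\ch_k$, each of even degree at least four. Its coefficients are constants or multiples of $(\log\sh)^{(2i)}(m)$ with $i\ge1$, so they are even functions of $m$.

\begin{prop}\label{prop:inst}
There are universal power series $F,I,J_1,J_2$ in $p$, without constant term and with coefficients meromorphic in $z$, such that for all $\alpha\in H^2(S)\oplus H^4(S)$,
\begin{equation}\label{eq:form}
p^{-3\chi}\big\langle\Phi(T^\vir)e^{\mu(\alpha)}\big\rangle_\ka=\exp\int_S\big(F+\ka I+K^2J_1+\eS J_2\big)\big(pe^{\alpha/4},\,z-K/2\big).
\end{equation}
The series $F,J_1,J_2$ are even in $p$. The series $I$ is odd in $p$ and odd in $z$.
\end{prop}

\begin{proof}
Take $t=-\alpha-4\log\sh(m)$, so that $\tilde p=pe^{\alpha/4}\sh(m)$. By \eqref{eq:W0} and \eqref{eq:Phi}, the logarithm of the left-hand side is
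\[
\int_S(4\tilde p^2+4\ka\tilde p)+\sum_{n\ge1}\frac1{n!}\Big(\text{cumulant of $n$ copies of }\int_S\cG\Big),
\]
because the term $\int_S\frac14(K^2+\eS)\log\tilde p$ cancels the factor $(p\sh z)^{-3\chi}$.

By Proposition \ref{prop:local}, the $n$-th cumulant is the integral of a universal series in $\tilde p,K,\ka,\eS$ whose coefficients are even functions of $m$. Its monomials have even degree at least $2n+2$, so the sum converges in powers of $p$. They are also invariant under $(\tilde p,\ka)\mapsto(-\tilde p,-\ka)$, and so they contain $K$ to an even power. Since $\ka^2=K^2$, the only possibilities are $\tilde p^{2i}$, $\ka\tilde p^{2i+1}$, $K^2\tilde p^{2i}$, and $\eS\tilde p^{2i}$. This gives \eqref{eq:form}, and the parity of $I$ in $z$ follows because $\sh$ is odd.
\end{proof}

\begin{prop}\label{prop:mono}
There are universal series $F^*,I^*,J_1^*,J_2^*$ without constant term, with $I^*$ odd in $z$, such that for $\beta^2=\beta K$ and $\ka=K-2\beta$,
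\[
Z_\beta(L)=\exp\int_S\big(F^*+\ka I^*+K^2J_1^*+\eS J_2^*\big)\big(pe^{L/4},\,z-K/2\big).
\]
\end{prop}

\begin{proof}
We have $T-T^\circ=T_{S^{[n_1]}}+T_{S^{[n_2]}}+N-N^\circ$. The first two summands are handled by \eqref{eq:Phi} with $r=1$. Apply \eqref{eq:GRR} to the two summands of $N$, with $g=\log(\sh(x+z)/\sh x)$, and combine them to get
\[
\Phi(N-N^\circ)\,\nu_a=\exp\Big(-\int_S\sum_{k\ge2}(\widehat A\Psi)^{(k)}(2a)\,\ch_k(I_1^\vee\otimes I_2)\Big),
\]
where
\[
\Psi''(x)=\log\frac{\sh(x+m)\sh(x-m)}{\sh(x+K/2)\sh(x-K/2)} .
\]
The function $\Psi''$ is even in each of $x$, $m$, and $K$.

Absorb the terms of degree two into $t$ on both Hilbert schemes, so that
\[
\tilde\La=p^4e^L\sh(m)^2e^{\Psi''(2a)} .
\]
The remaining terms have degree at least three. We expand in cumulants, using \eqref{eq:rank1base} and Proposition \ref{prop:local}. Exchanging $I_1$ and $I_2$ multiplies $\ch_k(I_1^\vee\otimes I_2)$ by $(-1)^k$ and preserves the functional. Hence a cumulant vanishes if it has an odd number of entries with $k$ odd. The other cumulants have even degree, so they are even in $K$, and their coefficients are even in $a$ and in $m$. Therefore
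\[
\log Z(a,L)=\int_S\big(\mathsf F+K^2\mathsf J_1+\eS\,\mathsf J_2\big)\big(pe^{L/4},a,m\big),
\]
for universal series whose coefficients are meromorphic and even in each of $a$ and $m$.

Take $a$ to be a scalar. The coefficients of $L^2$, $K^2$, and $\eS$ in $\log Z(a,L)$ are then $(p\partial_p)^2\mathsf F/32$, $\mathsf J_1+\partial_m^2\mathsf F/8$, and $\mathsf J_2$. These three intersection numbers are linearly independent as $(S,L)$ varies. The regularity of $Z(a,L)$ thus shows that $\mathsf F,\mathsf J_1,\mathsf J_2$ have no pole along $2a=m$.

We may now substitute $2a=z+\beta-K=m-\ka/2$ and expand in $\ka$, using $\ka^2=K^2$. This gives the stated form, with $I^*(p,m)=-\frac14(\partial_a\mathsf F)(p,m/2,m)$, which is odd in $m$.
\end{proof}

Write $\delta=p\,\partial_p$, and let a prime denote $\partial_z$. When $\alpha=L+\lambda\,\pt$ with $L\in H^2(S)$, Taylor expansion turns the exponent in \eqref{eq:form} into
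\begin{equation}\label{eq:expand}
\frac{L^2}{32}\delta^2F-\frac{LK}8\delta F'+\frac\lambda4\delta F+\frac{\ka L}4\delta I-\frac{\ka K}2I'+K^2J+\eS J_2,
\end{equation}
where $J=J_1+F''/8$. The same expansion holds for the starred series.

\section{Proofs of the main results}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:inst}]
By Theorem \ref{thm:desc} and Proposition \ref{prop:inst}, $\overline\chi_{-y}(M,L)$ is the coefficient of $p^\vd$ in
\begin{equation}\label{eq:structure}
2^{2-\chi+K^2}\sum_\beta(-1)^{\beta c_1}\SW(\beta)\exp\big(\text{\eqref{eq:expand} with }\ka=K-2\beta,\ \lambda=0\big).
\end{equation}
We must find $F,I,J,J_2$.

First let $S$ be an elliptic K3 surface. The classes $c_1=\Sigma$ and $c_1=\Sigma+f$, with polarizations making $c_1H$ odd, realize every even value of $\vd$. Since $F$ and $J_2$ are even in $p$, Theorem \ref{thm:K3} gives
\[
e^{12J_2}=U(p^2,y),\qquad \tfrac1{16}\delta^2F=\log V(p^2,y)=\sum_{n,d\ge1}\frac{n^2}d\,p^{2nd}\sh(dz)^2 .
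\]
Because $F$ has no constant term, it follows that
\begin{equation}\label{eq:F}
F=4\sum_{n,d\ge1}\frac{p^{2nd}\sh(dz)^2}{d^3},\qquad -\tfrac18\delta F'=\log R(p^2,y).
\end{equation}

Next blow up this surface and take $L=0$ and first Chern class $c_1-kC$. Now $K^2=-1$ and $\eS=25$, and the basic classes $0$ and $C$ have $\ka K=-1$ and $\ka K=1$. Thus \eqref{eq:structure} becomes $e^{24J_2}$ times
\[
\tfrac12e^{J_2-J}\big(e^{I'/2}+(-1)^ke^{-I'/2}\big).
\]
This factor has the parity of $k$ as a series in $p$, and the two choices of $c_1$ detect all coefficients of that parity. By Theorem \ref{thm:KLT}, it equals $\Theta_k$. Adding and subtracting the cases $k=0$ and $k=1$ gives
\begin{equation}\label{eq:J}
e^{J_2-J\pm I'/2}=\theta_3(\pm p,y^{1/2})/\bar\eta(p^4)^2 .
\end{equation}
By the Jacobi triple product,
\[
I'=\log\frac{\theta_3(p,y^{1/2})}{\theta_3(-p,y^{1/2})}=2\sum_{n,d\text{ odd}}\frac{p^{nd}(y^{d/2}+y^{-d/2})}d .
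\]
Since $I$ is odd in $z$, there is no constant of integration, and
\begin{equation}\label{eq:I}
I=4\sum_{n,d\text{ odd}}\frac{p^{nd}\sh(dz)}{d^2},\qquad \tfrac14\delta I=\tfrac12\log X .
\end{equation}

Finally, on any surface we have $\eS=12\chi-K^2$ and $\ka K=K^2-2\beta K$. The last three terms of \eqref{eq:expand} therefore sum to
\[
12\chi J_2-K^2(J_2-J+I'/2)+\beta K\,I' .
\]
Substituting \eqref{eq:F}, \eqref{eq:J}, and \eqref{eq:I} into \eqref{eq:structure} proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mono}]
By Theorems \ref{thm:GT} and \ref{thm:AKL}, it suffices to compute the ratio $Z_\beta(L)/Z_\beta(0)$. By Proposition \ref{prop:mono},
\begin{equation}\label{eq:ratio}
\log\frac{Z_\beta(L)}{Z_\beta(0)}=\frac{L^2}{32}\delta^2F^*-\frac{LK}8\delta(F^*)'+\frac{\ka L}4\delta I^* .
\end{equation}

Let $S$ be a K3 surface and $\beta=0$. By the Carlsson--Okounkov formula \cite{CO}, the class $c_{n_1+n_2}(R\Gamma(\cO)-\RHom(I_2,I_1))$ is zero for $n_1\ne n_2$, and is the diagonal for $n_1=n_2=n$. On the diagonal, each of the four blocks of $T-T^\circ$ is the tangent bundle of $S^{[n]}$, with weight $0$, $0$, $z$, or $-z$. The remaining integrand is $e^{2\mu(L)}$ times the product, over the Chern roots $x$ of that bundle, of
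\[
\Big(\frac{x\sh(x+z)}{\sh x}\Big)^2\,\frac{\sh x}x\cdot\frac{\sh(x+2z)}{\sh(x+z)\sh(x-z)} .
\]
The tangent bundle is symplectic, so $\prod\sh(x-z)=\prod\sh(x+z)$. The product is therefore $\prod x\sh(x+2z)/\sh x$, and Theorem \ref{thm:K3} yields
\[
Z_0(L)=\sum_np^{8n}\,\overline\chi_{-y^2}(S^{[n]},2L)=U(p^8,y^2)^2V(p^8,y^2)^{2L^2}.
\]
Hence
\[
F^*=\sum_{n,d\ge1}\frac{p^{8nd}\sh(2dz)^2}{d^3},\qquad -\tfrac18\delta(F^*)'=2\log R(p^8,y^2).
\]

Now compare the basic classes $0$ and $C$ on the blow-up, with $L=0$. By \eqref{eq:expand}, the coefficient of $\beta K$ in $\log Z_\beta(0)$ is $(I^*)'$. Theorem \ref{thm:AKL} and the triple product give
\[
(I^*)'=\log\frac{\theta_2(p^4,y)}{pb\,\theta_3(p^4,y)}=\sum_{n\ge1}(-1)^n\log\big((1+p^{4n}y)(1+p^{4n}/y)\big).
\]
Since $I^*$ is odd in $z$,
\[
I^*=\sum_{n,d\ge1}(-1)^{n+d-1}\frac{p^{4nd}\sh(2dz)}{d^2},\qquad\tfrac14\delta I^*=\log X_* .
\]
Substituting these values into \eqref{eq:ratio} proves the theorem.
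\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Verlinde}]
In Theorem \ref{thm:inst}, replace $p$ by $py^{1/2}$, which removes the factor $y^{-\vd/2}$, and put $y=0$. The series $U$, $V$, and $1/R$ become $(1-p^2)^{-1}$. The series $\bar\eta$ becomes $1$, the series $\theta_3(\pm p,y^{1/2})$ becomes $1\pm p$, and $X$ becomes $(1+p)/(1-p)$. Collecting exponents gives the first formula. On a minimal surface of general type, the term for $\beta=K$ is obtained from the term for $\beta=0$ by changing the sign of $p$ and multiplying by $(-1)^{\chi+Kc_1}=(-1)^\vd$. The two terms contribute equally, and the second formula follows.
\end{proof}

\begin{cor}\label{cor:GN}
Assume the hypotheses of Theorem \ref{thm:inst}. Let $\alpha\in H^2(S;\CC)$, and let $\sigma_1(n)$ be the sum of the divisors of $n$. Then $\int_{[M]^\vir}c(T^\vir)e^{\mu(\alpha)+\lambda\mu(\pt)}$ is the coefficient of $p^\vd$ in
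\begin{multline*}
\frac{2^{2-\chi+K^2}}{\bar\eta(p^2)^{12\chi}}\Big(\frac{\bar\eta(p^4)^2}{\theta_3(p,1)}\Big)^{K^2}\exp\Big(\sum_{n\ge1}\big(\tfrac12n\alpha^2-2\alpha K+2\lambda\big)\sigma_1(n)p^{2n}\Big)\\
\times\sum_\beta(-1)^{\beta c_1}\SW(\beta)\Big(\frac{\theta_3(p,1)}{\theta_3(-p,1)}\Big)^{\beta K}\exp\Big((K-2\beta)\alpha\sum_{n\text{ odd}}\sigma_1(n)p^n\Big).
\end{multline*}
\end{cor}

\begin{proof}
Rescale the Chern roots by $z$. Since $x\sh(zx+z)/\sh(zx)$ tends to $1+x$, the integral is the limit as $z\to0$ of
\[
\int_{[M]^\vir}\Phi(T^\vir)\exp\big(\mu(\alpha)/z+\lambda\mu(\pt)/z^2\big).
\]
Evaluate this by Theorem \ref{thm:desc} and \eqref{eq:expand}. By \eqref{eq:F} and \eqref{eq:I},
\[
\delta F=8z^2\sum_{n\ge1}\sigma_1(n)p^{2n}+O(z^4),\qquad \delta I=4z\sum_{n\text{ odd}}\sigma_1(n)p^n+O(z^3),
\]
and the formula follows.
\end{proof}

\end{document}
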